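\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SL}{SL}
\newcommand{\rk}{\operatorname{rk}_{\bR}}
\newcommand{\step}[1]{\medskip\noindent\textsc{Step #1.}}

\begin{document}

\title[A sharp theorem of Tits type]{A sharp theorem of Tits type for automorphism groups: dynamical rank and nilpotency class}
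\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of automorphisms, without non-abelian free subgroups, of an $n$-dimensional projective variety in any characteristic. Up to finite index, $G$ acts on the N\'eron--Severi space through an extension of $\bZ^r$ by a unipotent group, and Hu proved that $r\le n-1$. We show that $r+c\le n-1$, where $c$ is the nilpotency class of the unipotent group, and that every such pair $(r,c)$ occurs. We also find the largest possible virtual derived length of the action. With $r$ replaced by the real rank, the inequality holds for all groups of automorphisms, and also on compact K\"ahler manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The Tits alternative \cite{Tits72} implies that a group of automorphisms of a compact K\"ahler manifold with no non-abelian free subgroup acts on cohomology through a virtually solvable group. Following the work of Dinh and Sibony \cite{DS04} on commutative groups, Keum, Oguiso and Zhang \cite{KOZ09} conjectured that such a group, modulo its elements of null entropy, is virtually free abelian of rank $r\le n-1$, where $n$ is the dimension. This was proved by Zhang \cite{Zhang09}, and by Hu \cite[Theorem~1.1]{Hu20} for projective varieties in arbitrary characteristic.

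The null-entropy part has been studied mainly in two extreme cases. When $r=n-1$, Dinh, Hu and Zhang \cite{DHZ15} showed in the K\"ahler setting that it acts on cohomology through a finite group. When $r=0$, Dinh, Lin, Oguiso and Zhang \cite{DLOZ22} bounded the virtual derived length of the action by $n-1$, and conjectured the same bound for the nilpotency class; see \cite{Li20} for the derived length in arbitrary characteristic. In this paper we prove the optimal inequality that ties the two parts of the group together.

Varieties are defined over an algebraically closed field $\Bbbk$ of any characteristic.

\begin{theorem}\label{thm-main}
Let $X$ be a projective variety of dimension $n\ge2$, and let $G\le\Aut(X)$ have no non-abelian free subgroup. Then $G$ has a finite-index subgroup $G_1$, with $G_1|_{\NS_\bR(X)}$ solvable and Z-connected, for which the following hold.
\begin{enumerate}
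\item The elements of null entropy form a normal subgroup $N(G_1)$, the group $N(G_1)|_{\NS_\bR(X)}$ is unipotent, and $G_1/N(G_1)$ is free abelian. If $c$ is the nilpotency class of the former and $r$ is the rank of the latter, then
\[ r+c\le n-1. \]
\item The derived length of $G_1|_{\NS_\bR(X)}$ is at most $3+\big\lfloor\log_2\frac{n-1}{3}\big\rfloor$.
\end{enumerate}
\end{theorem}

Here $G|_V$ is the group of linear maps induced by $G$ on a space $V$. It is \emph{Z-connected} if its Zariski closure is connected. An automorphism has \emph{null entropy} if its spectral radius on $\NS_\bR(X)$ is $1$. The trivial group has nilpotency class $0$.

\begin{remark}
(1) Both assertions are optimal for every $n$ and every $\Bbbk$. Each pair of non-negative integers with $r+c\le n-1$ occurs, and the bound in (2) is attained; see Example~\ref{eg-sharp}.

(2) The inequality does not follow from separate bounds on $r$ and $c$, and it depends on the integral structure of $\NS(X)$. Indeed, for an elliptic curve $E$, the upper triangular subgroup of $\SL_n(\bR)$ preserves the nef cone and the intersection form of $E^n$. Its real rank and the class of its unipotent radical are both $n-1$.
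\end{remark}

Our second theorem removes the hypothesis on free subgroups, covers K\"ahler manifolds, and takes the Kodaira dimension into account. For a projective variety $X$, put $V=\NS_\bR(X)$, and let $\kappa$ be the Iitaka dimension of the canonical sheaf of the normalization of $X$. For a compact K\"ahler manifold, put $V=H^{1,1}(X,\bR)$, define null entropy using this space, and let $\kappa$ be the Kodaira dimension.

The \emph{real rank} $\rk(G)$ is the dimension of a maximal $\bR$-split torus in the Zariski closure of $G|_V$. In Theorem~\ref{thm-main} one has $r\le\rk(G)$. If all elements of a group $N$ have null entropy, then $N|_V$ has a unipotent subgroup $U$ of finite index. Let $c(N)$ be the nilpotency class of $U$. Let $\ell(N)$ be the largest $j\ge0$ such that $(u_1-1)\cdots(u_j-1)\ne0$ for some $u_i\in U$. Neither number depends on $U$.

\begin{theorem}\label{thm-general}
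Let $X$ be a projective variety or a compact K\"ahler manifold, of dimension $n\ge2$. Let $G$ be any subgroup of $\Aut(X)$, and $N$ a normal subgroup of $G$ whose elements have null entropy. Then
\[ \rk(G)+c(N)\ \le\ \rk(G)+\tfrac12\ell(N)\ \le\ n-\max\{1,\kappa\}. \]
\end{theorem}

The dependence on $\kappa$ is optimal as well (Example~\ref{eg-kappa}). The Zariski closure of $G|_V$ may have a unipotent radical larger than the one coming from null-entropy subgroups of $G$. We do not know whether $c(N)$ can be replaced by the class of this radical.

The proof uses a variant of the quasi-nef sequences of \cite{Zhang09}. From $N$ we construct a chain of $\ell(N)/2+1$ multilinear forms that are invariant under all of $G$. We then show that each of them lowers the bound on the real rank by one. Nef classes obtained from unipotent orbits are already used in \cite{DHZ15,DLOZ22}, and the drop in rank is modelled on the one caused by an invariant fibration \cite[Lemma~2.10]{Zhang09}, \cite[Lemma~4.1]{Hu20}. Our argument does not need a fibration.

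Section~\ref{sec-prelim} contains preliminaries on unipotent groups, the Hodge index theorem and split tori. Theorems~\ref{thm-main} and~\ref{thm-general} are proved in Sections~\ref{sec-main} and~\ref{sec-general}.

\section{Preliminaries}\label{sec-prelim}

\noindent
Unless stated otherwise, $X$ and $V$ are as in Theorem~\ref{thm-general}. Let $P\subset V$ be the nef cone. We call its interior points \emph{ample} in the K\"ahler case too, and we fix an ample class $h$. We use the following facts; see \cite[\S2.5]{Hu20} and \cite{DN06} for the last two.
\begin{enumerate}
\item[(H1)] A product of $n$ nef classes is non-negative, and $h^n>0$.
\item[(H2)] For nef $y_1,\dots,y_{n-2}$, the bilinear form $(v,v')\mapsto vv'y_1\cdots y_{n-2}$ has at most one positive eigenvalue.
\item[(H3)] The bilinear form $(v,v')\mapsto vv'h^{n-2}$ is non-degenerate.
\end{enumerate}
We identify automorphisms with their pullback operators, and write $gv$ for $g^*v$.

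\subsection{Unipotent groups}

Let $\Lambda$ be $\NS(X)$ in the projective case and $H^2(X,\bZ)$ in the K\"ahler case, modulo torsion. We call $G$ \emph{neat} if $G|_V$ is Z-connected and $G$ acts trivially on $\Lambda/3\Lambda$. Every $G$ has a neat subgroup of finite index.

A null-entropy element of a neat group is unipotent on $\Lambda$. Indeed, its spectral radius on $\Lambda$ is $1$; in the K\"ahler case this is well known, and also follows from \eqref{eq-dominate} below. By Kronecker's theorem each eigenvalue $\zeta$ is a root of unity. Since $(\zeta-1)/3$ is an algebraic integer, $\zeta=1$.

Let $N$ be a null-entropy subgroup of a neat group. Let $I\subset\End(V)$ be the span of the operators $u-1$ with $u\in N$. By Kolchin's theorem, $I$ is a nilpotent algebra. Then $\ell(N)$ is the largest $j$ with $I^jV\neq0$, where $I^0V=V$. Passing to a finite-index subgroup of $N$ does not change the Zariski closure of $N|_V$, so it changes neither $I$ nor $c(N)$.

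For a finite tuple $\bu=(u_1,\dots,u_q)$ of elements of $N$, the operator
\[ \bu(m)\coloneqq u_1^m\cdots u_q^m=\sum_{j\ge0}p_j(\bu)\,m^j\qquad(m\in\bZ) \]
is a polynomial in $m$. Its coefficients $p_j(\bu)$ are rational operators on $\Lambda\otimes\bR$.

\begin{lemma}\label{lem-unip}
The following assertions hold.
\begin{enumerate}
\item The vectors $p_j(\bu)y$ with $y\in P$ lie in $I^jV$. As $\bu$ and $y$ vary, they span $I^jV/I^{j+1}V$.
\item Let $R\supset I^{j+1}V$ be an $N$-invariant subspace. Then a product of $m$ elements of a fixed finite subset of $N$ has norm $O(m^j)$ on $V/R$.
\item $2c(N)\le\ell(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $u_i^m=\exp(m\log u_i)$, with $\log u_i\in I$. This gives the first claim. For integers $t_i$, the operator $p_j(u_1^{t_1},\dots,u_j^{t_j})$ is a polynomial in the $t_i$. Its coefficient of $t_1\cdots t_j$ is $\log u_1\cdots\log u_j$, which is congruent to $(u_1-1)\cdots(u_j-1)$ modulo $I^{j+1}$. This gives the second claim.

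(2) Write each factor as $1+(u-1)$ and expand. Terms with more than $j$ factors from $I$ vanish on $V/R$.

(3) Suppose that $c=c(N)\ge1$, and take $z\ne1$ in the $c$-th term of the lower central series of $N|_V$. Then $z-1\in I^c$. If $2c>\ell(N)$, then $(z-1)^2=0$. So $z^my=y+m(z-1)y$ is nef for all $y\in P$ and $m\in\bZ$. Since $P$ contains no line, $z=1$, a contradiction.
\end{proof}

\subsection{Quasi-nef forms}

Let $\Theta$ be a symmetric $d$-linear form on $V$. We call $d$ its \emph{degree}, and write $\Theta v_1\cdots v_j$ for the form of degree $d-j$ obtained by fixing $j$ arguments. For $d\ge1$, put
\[ R_\Theta=\{v\in V:\Theta v=0\},\qquad P_\Theta=\overline{P+R_\Theta}. \]
Let $\|\cdot\|_\Theta$ be a norm on $V/R_\Theta$, viewed as a seminorm on $V$.

\begin{definition}[cf.\ \cite{Zhang09}]
\emph{Quasi-nef forms} are defined recursively. The intersection form is quasi-nef. If $\Theta$ is quasi-nef of positive degree and $x\in P_\Theta\setminus R_\Theta$, then $\Theta x$ is quasi-nef.
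\end{definition}

For $d\ge2$ we have $P_\Theta\subset P_{\Theta x}$. By induction and continuity, a quasi-nef form $\Theta$ is non-negative on $P_\Theta$ and satisfies (H2) for classes in $P_\Theta$.

We often use the following observation. If a multilinear form is non-negative on $P$ and vanishes on one tuple of ample classes, then it is zero. This holds because $Ca-y$ is nef whenever $a$ is ample, $y\in P$ and $C\gg0$. In particular, quasi-nef forms are positive on ample classes, and $P_\Theta\cap(-P_\Theta)=R_\Theta$.

\subsection{Consequences of the Hodge index theorem}

The first inequality below is a known Pl\"ucker-type inequality for Lorentzian forms; see \cite{AS23,BHKL}. The second is a version of Siu's inequality. We include the proofs.

\begin{lemma}\label{lem-ptolemy}
Let $\Theta$ be quasi-nef of degree $d\ge1$.
\begin{enumerate}
\item If $d=2$ and $a,b,x,y\in P_\Theta$, then
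\[ \sqrt{(\Theta ya)(\Theta xb)}\le\sqrt{(\Theta yb)(\Theta xa)}+\sqrt{(\Theta yx)(\Theta ab)}. \]
In particular, $(\Theta ya)(\Theta x^2)\le4(\Theta yx)(\Theta xa)$.
\item If $y\in P_\Theta$, $L$ is ample and $L'-L$ is nef, then
\[ \frac{\Theta yL'^{\,d-1}}{\Theta L'^{\,d}}\le4^{d-1}\,\frac{\Theta yL^{d-1}}{\Theta L^d}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replace the diagonal of the Gram matrix of the four classes by zeros. This subtracts a positive semi-definite matrix, so the result has at most one positive eigenvalue. Its trace is zero, hence its determinant is at most $0$. If $\alpha,\beta,\gamma$ are the three square roots, the determinant equals
\[ -(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma). \]
This would be positive if $\alpha>\beta+\gamma$.

(2) Consider the ratio $(\Theta y\Omega)/(\Theta L\Omega)$ for $\Omega=L^iL'^{\,d-1-i}$. By (1), it is multiplied by at most $4$ when one factor $L$ of $\Omega$ is replaced by $L'$. Finally, $\Theta LL'^{\,d-1}\le\Theta L'^{\,d}$.
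\end{proof}

\begin{lemma}[{cf.\ \cite[Corollaire~3.5]{DS04}}]\label{lem-isotropic}
Let $\Theta$ be quasi-nef of degree $d\ge2$. Let $x\in P_\Theta\setminus R_\Theta$ and $v\in V$ satisfy $\Theta x^2=\Theta xv=0$. Then the form $-\Theta v^2$ is non-negative on $P$. If $\Theta v^2h^{d-2}=0$, then $\Theta v\in\bR\,\Theta x$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a product of $d-2$ ample classes, let $q=\Theta\Omega$, and let $a$ be ample. Put $t=q(v,a)/q(x,a)$. Then $v-tx$ lies in $a^\perp$, where $q$ is negative semi-definite. Hence $q(v,v)=q(v-tx,v-tx)\le0$.

If $\Theta v^2h^{d-2}=0$, then $\Theta v^2=0$, so $v-tx$ lies in the kernel of $q$. Thus the ratio $(\Theta v\Omega a)/(\Theta x\Omega a)$ does not depend on $a$. By symmetry it does not depend on any factor of $\Omega$ either. So it is constant.
\end{proof}

\subsection{Split tori}

The next lemma lets us compute the real rank from one element of $G$.

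\begin{lemma}\label{lem-generic}
Suppose that the Zariski closure $\bG$ of $G|_V$ is connected. There exist $g\in G$ and a maximal $\bR$-split torus $A\subset\bG$, with weight decomposition $V=\bigoplus_{w}V_w$, such that $g$ preserves each $V_w$, all eigenvalues of $g$ on $V_w$ have the same modulus $e^{\tau_w}$, and the numbers $\tau_w$ are distinct.
\end{lemma}

\begin{proof}
An element of a connected semisimple real algebraic group is called $\bR$-regular if its hyperbolic Jordan component lies in an open Weyl chamber of a maximal split torus. By \cite[Theorem~6.8]{AMS95}, a Zariski dense subgroup has a finite subset $M$ such that, for every element $g$, some element of $Mg$ is $\bR$-regular. Apply this to the quotient of $\bG$ by its solvable radical. Then finitely many translates of the set of elements with $\bR$-regular image cover $G|_V$. So this set is Zariski dense in $\bG$.

Choose $g$ in this set with as many distinct eigenvalues on $V\otimes V$ as an element of $\bG$ can have. This is a Zariski open condition. Let $T$ be a maximal torus of $\bG$, defined over $\bR$, that contains the semisimple part $g_s$. The image of $T$ in the semisimple quotient centralizes an element of an open Weyl chamber, so it contains a maximal split torus. Hence the split part $A$ of $T$ is a maximal split torus of $\bG$.

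By our choice, $g_s$ separates the weights of $T$ on $V\otimes V$. Two weights $\omega,\omega'$ of $T$ on the complexification of $V$ agree on $A$ if and only if $\omega\bar\omega=\omega'\bar\omega'$. This is therefore equivalent to $|\omega(g_s)|=|\omega'(g_s)|$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

\noindent
In Lemma~\ref{lem-growth} and Propositions~\ref{prop-flag} and~\ref{prop-rank}, $X$ is projective or K\"ahler, $G$ is any neat group, and $N$ is a normal subgroup of null entropy. For an $N$-invariant quasi-nef form $\Theta$ of positive degree, let $\ell(\Theta)$ be the largest $j$ with $I^jV\not\subset R_\Theta$. For the intersection form this is $\ell(N)$, by (H3).

The first lemma shows that multiplying by any power of an invariant class lowers $\ell$ by at most two.

\begin{lemma}\label{lem-growth}
Let $\Theta$ be an $N$-invariant quasi-nef form of degree $d$. Let $x\in P_\Theta$ be fixed by $N$ modulo $R_\Theta$, and suppose that $\Theta x^k\ne0$, where $1\le k\le d$. If $k=d$, then $\ell(\Theta)=0$. If $k<d$, then $\ell(\Theta)\le\ell(\Theta x^k)+2$.
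\end{lemma}

\begin{proof}
Put $\rho(y)=(\Theta x^{k-1}yh^{d-k})/(\Theta x^kh^{d-k})$. We claim that $\rho>0$ on $P_\Theta\setminus R_\Theta$. Suppose that $y\in P_\Theta$ and $\Theta x^jy=0$, with $1\le j\le k-1$. Apply Lemma~\ref{lem-ptolemy}(1) to $\Xi=\Theta x^{j-1}h^{d-j-1}$. It gives
\[ (\Xi yh)(\Xi x^2)\le4(\Xi yx)(\Xi xh)=0. \]
Since $\Xi x^2>0$, we get $\Theta x^{j-1}y=0$. The claim follows by descending induction on $j$. By compactness, $\|y\|_\Theta\le C\rho(y)$ on $P_\Theta$.

If $k=d$, then $\rho$ is $N$-invariant. So the unipotent group $N$ has bounded orbits on $V/R_\Theta$, and it acts trivially there.

Let $k<d$, and put $\Theta'=\Theta x^k$ and $\ell'=\ell(\Theta')$. Fix $u\in N$, let $h'=u^{-1}h$, and put
\[ \rho_i(y)=\frac{\Theta x^{k-1}y\,h'^{\,i}h^{d-k-i}}{\Theta x^k\,h'^{\,i}h^{d-k-i}}\qquad(0\le i\le d-k). \]
Then $\rho_0(y)=\rho(y)$ and $\rho_{d-k}(y)=\rho(uy)$. For $y\in P$, apply Lemma~\ref{lem-ptolemy}(1) to $\Xi=\Theta x^{k-1}h'^{\,i}h^{d-k-1-i}$ with $a=h'$ and $b=h$, and divide by $\sqrt{(\Xi xh)(\Xi xh')}$. Since $\Xi xy\le C\|y\|_{\Theta'}$, we obtain $\sqrt{\rho_{i+1}(y)}\le\sqrt{\rho_i(y)}+C\|y\|_{\Theta'}^{1/2}$. Summing over $i$ gives
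\begin{equation}\label{eq-triangle}
\sqrt{\rho(uy)}\le\sqrt{\rho(y)}+C_u\|y\|_{\Theta'}^{1/2}\qquad(y\in P).
\end{equation}

Now fix $\bu=(u_1,\dots,u_q)$ and $y\in P$. Apply \eqref{eq-triangle} to each of the $qm$ factors of $\bu(m)$ in turn. By Lemma~\ref{lem-unip}(2), each error term is $O(m^{\ell'/2})$. Hence $\|\bu(m)y\|_\Theta=O(m^{\ell'+2})$, and $p_j(\bu)y\in R_\Theta$ for $j>\ell'+2$. Lemma~\ref{lem-unip}(1) with $j=\ell(\Theta)$ now shows that $\ell(\Theta)\le\ell'+2$.
\end{proof}

We call a form \emph{semi-invariant} if each element of $G$ multiplies it by a positive number. Such a form is $N$-invariant, since $N$ is unipotent.

\begin{proposition}\label{prop-flag}
Let $\Theta_0$ be a semi-invariant quasi-nef form of positive degree. Then $\ell(\Theta_0)=2s$ is even, and there are semi-invariant quasi-nef forms
\[ \Theta_{i+1}=\Theta_ix_i^{k_i}\qquad(0\le i<s,\ \ x_i\in P_{\Theta_i},\ \ k_i\ge1) \]
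of positive degree with the following properties.
\begin{enumerate}
\item $\ell(\Theta_i)=2(s-i)$.
\item The space $W_i=I^{2(s-i)}V+R_{\Theta_i}$ contains $x_i$. For $y_j\in W_i$ we have $\Theta_iy_1\cdots y_{k_i}\in\bR\,\Theta_{i+1}$ and $\Theta_iy_1\cdots y_{k_i+1}=0$.
\item If $X$ is projective and $\Theta_0$ is rational, then all $\Theta_i$ are rational and $G$-invariant.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to perform one step. Let $\Theta$ be semi-invariant and quasi-nef of degree $d$, with $\ell=\ell(\Theta)>0$. Put $W=I^\ell V+R_\Theta$ and $F=W\cap P_\Theta$. Both are $G$-invariant, because $N$ is normal. Moreover, $N$ acts trivially on $W/R_\Theta$.

For $y\in P$, the vectors $m^{-\ell}\bu(m)y$ converge to $p_\ell(\bu)y$ modulo $R_\Theta$ as $m\to\pm\infty$. So both $p_\ell(\bu)y$ and $(-1)^\ell p_\ell(\bu)y$ lie in $F$. By Lemma~\ref{lem-unip}(1), $\ell$ is even and the convex cone $F$ spans $W$.

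Choose $x$ in the interior $F^\circ$ of $F$ in $W$. Let $k\in[1,d]$ be the largest integer with $\Theta'\coloneqq\Theta x^k\ne0$. By Lemma~\ref{lem-growth}, $k<d$. For $y\in F^\circ$ and $C\gg0$, both $Cx-y$ and $Cy-x$ lie in $F$. Therefore
\[ \Theta y_1\cdots y_k\ne0\quad\text{and}\quad\Theta y_1\cdots y_{k+1}=0\qquad\text{for }y_j\in F^\circ. \]
Lemma~\ref{lem-isotropic}, applied to $\Theta y_1\cdots y_{k-1}$ with $v=y_k$, shows that $\Theta y_1\cdots y_k$ is a multiple of $\Theta y_1\cdots y_{k-1}x$. Repeating this for the other factors, we find that it is a multiple of $\Theta'$. Since $F^\circ$ spans $W$, this proves (2). As $G$ preserves $F^\circ$, it also proves that $\Theta'$ is semi-invariant.

We have $W\subset R_{\Theta'}$, so $\ell(\Theta')<\ell$. The number $\ell(\Theta')$ is even, and it is at least $\ell-2$ by Lemma~\ref{lem-growth}. This proves (1).

If $X$ is projective and $\Theta$ is rational, then $W$ is a rational subspace. So we can take $x$ rational, and then $\Theta'$ is rational. A rational semi-invariant form spans a line that meets the lattice of integral forms in a copy of $\bZ$ preserved by $G$. It is therefore invariant.
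\end{proof}

Next we show that each invariant form imposes one linear condition on a split torus. The idea is to follow the dominant monomials of the forms along a degenerating family of ample classes, in the spirit of the tropicalization of Lorentzian polynomials in \cite{BH20}.

\begin{proposition}\label{prop-rank}
Let $\Psi_0$ be the intersection form, and let $\Psi_{i+1}=\Psi_iy_i\neq0$ with $y_i\in P_{\Psi_i}$, for $0\le i<j\le n-1$. If $b$ of the forms $\Psi_0,\dots,\Psi_j$ are $G$-invariant, then $\rk(G)\le n-b$.
\end{proposition}

\begin{proof}
Take $g$, $A$ and $\tau_w$ as in Lemma~\ref{lem-generic}. We write the weights $w$ additively, as linear forms on the Lie algebra $\mathfrak a$ of $A$. Decompose the polynomial $f_i(v)=\Psi_iv^{n-i}$ as $\sum_\mu f_{i,\mu}$, where $f_{i,\mu}$ has degree $\mu_w$ in $V_w$. If $\Psi_i$ is $G$-invariant, then it is $A$-invariant, so
\begin{equation}\label{eq-weights}
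\sum_w\mu_w\,w=0\qquad\text{whenever }f_{i,\mu}\ne0.
\end{equation}

\step{1} We construct the ample classes. Choose integers $t_w$ and a real vector $\varphi=(\varphi_w)$ such that
\begin{equation}\label{eq-convex}
\varphi_{w'}>\varphi_w+t_w(\tau_{w'}-\tau_w)\qquad(w\ne w').
\end{equation}
For example, take $\varphi_w=C\tau_w^2$ and $t_w=\lfloor2C\tau_w\rfloor$ with $C\gg0$. After perturbing $\varphi$, we may assume that the numbers $\langle\mu,\varphi\rangle=\sum\mu_w\varphi_w$ are distinct for distinct multidegrees $\mu$ of total degree at most $n$. Let $\mu^i$ maximize $\langle\mu,\varphi\rangle$ among the $\mu$ with $f_{i,\mu}\ne0$.

Let each $\eps_w$ range over a ball in $V_w$ centred at $0$, so small that $\frac12h\pm\eps_w\in P$. For integers $m\ge1$, consider the ample classes
\[ L_m(\varphi,\eps)=\sum_we^{m(\varphi_w-t_w\tau_w)}\,g^{mt_w}(h+\eps_w). \]
By \eqref{eq-convex}, the $V_w$-component of $L_m(\varphi,\eps)$ has norm at most $e^{m\varphi_w+o(m)}$. As $\eps$ varies, these classes cover a translate of a product of balls in the spaces $V_w$, of radii $e^{m\varphi_w-o(m)}$. It follows that every non-zero multihomogeneous polynomial $Q$ of multidegree $\mu$ satisfies
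\begin{equation}\label{eq-size}
\max_\eps|Q(L_m(\varphi,\eps))|=e^{m\langle\mu,\varphi\rangle+o(m)}.
\end{equation}
The upper bound is clear. For the lower bound, rescale the balls to unit balls. Translation does not change the top-degree part of $Q$, and the coefficients of a polynomial of bounded degree are bounded by a constant times its maximum on a product of unit balls.

Apply \eqref{eq-size} to $f_{i,\mu^i}$, and its upper bound to the other components of $f_i$. This gives
\begin{equation}\label{eq-dominant}
f_i(L_m(\varphi,\eps))=e^{m\langle\mu^i,\varphi\rangle+o(m)}
\end{equation}
for a suitable $\eps=\eps(m)$. Since $\Psi_i$ is non-negative on $P$, changing $\eps$ changes the left side by a factor of at most $3^n$. So \eqref{eq-dominant} holds uniformly in $\eps$.

\step{2} We claim that $\mu^{i+1}_w\le\mu^i_w$ for all $w$. Obtain $\varphi'$ by increasing $\varphi_w$ so slightly that \eqref{eq-convex} and the order of the numbers $\langle\mu,\varphi\rangle$ are preserved. Put $L=L_m(\varphi,0)$ and $L'=L_m(\varphi',0)$. Then $L'-L$ is nef, so Lemma~\ref{lem-ptolemy}(2) gives
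\[ f_{i+1}(L')/f_i(L')\le4^n f_{i+1}(L)/f_i(L). \]
By \eqref{eq-dominant}, $\langle\mu^{i+1}-\mu^i,\varphi'-\varphi\rangle\le0$, which is the claim.

Regard multidegrees as multisets of weights. By the claim, we can list the members of $\mu^0$ as $\chi_1,\dots,\chi_n$ so that $\mu^i$ consists of $\chi_{i+1},\dots,\chi_n$. By \eqref{eq-weights}, $\chi_{i+1}+\dots+\chi_n=0$ whenever $\Psi_i$ is invariant. So the image of
\[ \chi=(\chi_1,\dots,\chi_n)\colon\mathfrak a\to\bR^n \]
lies in a subspace of dimension $n-b$.

\step{3} We claim that $\chi$ is injective. Since $A$ acts faithfully, it suffices to show that every weight lies in the span of the $\chi_i$. Suppose that the set $S$ of weights outside this span is non-empty.

By (H3), every weight occurs in some non-zero component of $f_0$. Among the multidegrees of these components that involve a weight from $S$, let $\mu$ maximize $\langle\mu,\varphi\rangle$. Then $\langle\mu,\varphi\rangle<\langle\mu^0,\varphi\rangle$. By \eqref{eq-weights}, $\mu$ involves two distinct weights $w,w'\in S$. Put $\alpha=\mu_w\ge1$ and $\beta=\mu_{w'}\ge1$.

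By \eqref{eq-size}, we can choose $L=L_m(\varphi,\eps)$ so that $\eta\coloneqq f_{0,\mu}(L)$ satisfies $|\eta|=e^{m\langle\mu,\varphi\rangle+o(m)}$. Then $\eta=o(f_0(L))$. Every other component of $f_0$ that involves $w$ or $w'$ has value $o(\eta)$ at $L$.

Let $L_w$ and $L_{w'}$ be the components of $L$ in $V_w$ and $V_{w'}$. The Hessian of $f_0$ at $L$ is the form $(v,v')\mapsto n(n-1)vv'L^{n-2}$. By Euler's identity, its Gram matrix on $L,L_w,L_{w'}$ is
\[ \begin{pmatrix}n(n-1)f_0(L)&O(\eta)\\ O(\eta)&\eta\,(B+o(1))\end{pmatrix},\qquad B=\begin{pmatrix}\alpha(\alpha-1)&\alpha\beta\\ \alpha\beta&\beta(\beta-1)\end{pmatrix}. \]
Divide $L$ by $f_0(L)^{1/2}$ and the other two vectors by $|\eta|^{1/2}$. Along a subsequence, the Gram matrices then converge to a block diagonal matrix with blocks $n(n-1)$ and $\pm B$. Since $\det B=\alpha\beta(1-\alpha-\beta)<0$, the limit has two positive eigenvalues. This contradicts (H2).

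Thus $\rk(G)=\dim\mathfrak a\le n-b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1)]
By \cite[Theorem~1]{Tits72}, $G|_V$ is virtually solvable. Choose a neat subgroup $G_1$ of finite index with $G_1|_V$ solvable. Its Zariski closure is a semidirect product of a torus $T$ defined over $\bR$ and a unipotent group.

By the Lie--Kolchin theorem, the eigenvalues on $V$ are given by characters $\omega_i$ of this closure. Consider the homomorphism $\psi=(\log|\omega_i|)_i$ on $G_1$. Since all determinants are $\pm1$, its kernel is $N(G_1)$. Its image is discrete, because there are only finitely many monic integral polynomials of given degree with bounded roots. The map $\psi$ extends to the real points of the closure, and it vanishes on the unipotent radical and on the maximal compact subgroup of $T(\bR)$. So its image spans a space of dimension at most $\rk(G_1)$. Hence $G_1/N(G_1)\simeq\bZ^r$ with $r\le\rk(G_1)$.

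The group $N=N(G_1)$ is unipotent on $V$, as $G_1$ is neat. Apply Proposition~\ref{prop-flag} to the intersection form. We obtain $s+1$ invariant forms $\Theta_0,\dots,\Theta_s$, where $s=\ell(N)/2\ge c$ by Lemma~\ref{lem-unip}(3). Multiplying by one class at a time places these forms in a chain as in Proposition~\ref{prop-rank}. Therefore
\[ r\le\rk(G_1)\le n-1-s\le n-1-c.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(2)]
Let $l$ be the derived length of $G_1|_V$. We must show that $n-1\ge3\cdot2^{l-3}$, and we may assume that $l\ge2$. This time apply Proposition~\ref{prop-flag} to the intersection form with $N=[G_1,G_1]$, which has null entropy by (1). The $(l-2)$-th derived subgroup of $N|_V$ is non-trivial, and it lies in the $2^{l-2}$-th term of the lower central series. Hence $s\ge c(N)\ge2^{l-2}$.

Let $k_s$ be the degree of $\Theta_s$, so that $n=k_0+\dots+k_s$. We claim that no two consecutive $k_i$ equal $1$. This gives $n\ge s+1+\lfloor(s+1)/2\rfloor\ge\frac32s+1$, as required.

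Suppose that $k_i=k_{i+1}=1$. Put $\Theta=\Theta_i$, and let $d$ be its degree. Put $\ell=\ell(\Theta)$ and $W'=I^{\ell-1}V+R_\Theta$. By Proposition~\ref{prop-flag}, $W_i/R_\Theta$ is the line spanned by $x_i$, and $G_1$ acts trivially on it. Since $\ell(\Theta_{i+1})=\ell-2$, we have $\Theta x_iv=0$ for $v\in W'$. By Lemma~\ref{lem-isotropic},
\[ q(v)=-\Theta v^2h^{d-2} \]
is a positive definite quadratic form on $W'/W_i$.

Take $y\in P$ and a tuple $\bu$, and write $a_j=p_j(\bu)y$. The form $\Theta(\bu(m)y)^2$ is non-negative on $P$. It is a polynomial in $m$ of degree at most $2\ell-2$, and its coefficient of $m^{2\ell-2}$ is $\Theta a_{\ell-1}^2+2\Theta a_\ell a_{\ell-2}$. So this coefficient is non-negative on $P$.

The form $\Theta a_\ell a_{\ell-2}$ is $G_1$-invariant. Indeed, it is a multiple of $\Theta_{i+2}$ if $i+1<s$, and it is a constant if $i+1=s$. Evaluating at $(g^{-1}h)^{d-2}$, we obtain
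\[ q(ga_{\ell-1})\le2\,\Theta a_\ell a_{\ell-2}h^{d-2}\qquad(g\in G_1). \]
The vectors $a_{\ell-1}$ span $W'/W_i$. So $G_1$ has bounded orbits on this rational subquotient of $V$, and hence acts on it through a finite group. By Z-connectedness the action is trivial.

Thus $G_1$ acts trivially on both $W'/W_i$ and $W_i/R_\Theta$, so it acts on $W'/R_\Theta$ through an abelian group. Then $N$ acts trivially on $W'/R_\Theta$. This means that $I^\ell V\subset R_\Theta$, contrary to the definition of $\ell$.
\end{proof}

The following construction combines the commutative examples of \cite[Example~4.5]{DS04} with unitriangular ones.

\begin{example}\label{eg-sharp}
Let $E$ be an elliptic curve over $\Bbbk$, and write $n=k_0+\dots+k_c$ with $k_i\ge1$. Let $A_i\subset\SL_{k_i}(\bZ)$ be the group of totally positive units of a totally real field of degree $k_i$, acting on its ring of integers. It is free abelian of rank $k_i-1$. Let $\Gamma\subset\SL_n(\bZ)$ be the group of block upper triangular matrices whose $i$-th diagonal block lies in $A_i$.

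The space $\NS_\bR(E^n)$ consists of the Hermitian matrices over $\End(E)\otimes\bR$, and $\gamma\in\Gamma$ acts by $H\mapsto\gamma^{t}H\gamma$. This action is faithful, and its spectral radius is the square of that of $\gamma$. So $N(\Gamma)$ is the block unitriangular group, which has class $c$. The quotient has rank $\sum(k_i-1)=n-1-c$. These numbers do not change in subgroups of finite index. Adding factors $E$ with trivial action gives all pairs with $r+c<n-1$.

Now let $l\ge2$ and $c=2^{l-2}$, and take block sizes $1,2,1,2,\dots$, so that $n=\lceil3c/2\rceil+1$. The Zariski closure of $\Gamma$ is $T\ltimes U$, where $T$ is a torus and $U$ is the block unitriangular group. The torus has no non-zero fixed vector in $U/[U,U]$. Hence the derived subgroup of the closure is $U$, whose derived length is $l-1$. So every finite-index subgroup of $\Gamma$ has derived length $l$. For $l=1$, take a single block of size $2$. Adding trivial factors shows that the bound in Theorem~\ref{thm-main}(2) is attained for every $n\ge2$.
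\end{example}

\section{Proof of Theorem~\ref{thm-general}}\label{sec-general}

\noindent
On a K\"ahler manifold the space $V$ need not be rational, so we need a substitute for Proposition~\ref{prop-flag}(3). For a class $x\in V$, we write $x^\nu$ for the intersection form with $\nu$ arguments set equal to $x$.

\begin{lemma}\label{lem-kahler}
Let $X$ be a compact K\"ahler manifold, $G$ a neat group and $N$ a normal subgroup of null entropy. Let $x$ be a $G$-invariant integral class represented by a semi-positive form. Suppose that $\Theta_0=x^\nu\ne0$, where $0\le\nu<n$; we allow $x=0$ if $\nu=0$. Then the forms $\Theta_i$ of Proposition~\ref{prop-flag} are $G$-invariant.
\end{lemma}

\begin{proof}
Put $d=n-\nu$ and $H=H^2(X,\bR)$. We first show that for $\alpha_1,\dots,\alpha_d\in H$ there is a constant $C$ such that
\begin{equation}\label{eq-dominate}
|x^\nu(g_1\alpha_1)\cdots(g_d\alpha_d)|\le C\,x^\nu(g_1h)\cdots(g_dh)\qquad\text{for all }g_a\in\Aut(X).
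\end{equation}
At a point of $X$, let $\omega_1,\dots,\omega_n$ be positive $(1,1)$-forms. Let $\beta_a$ be a real $2$-form of norm at most $1$ with respect to $\omega_a$. For $t_a>0$, each $t_a\beta_a$ has norm at most $1$ with respect to $\omega_t=\sum t_a\omega_a$. Hence
\[ t_1\cdots t_n\,|\beta_1\wedge\dots\wedge\beta_n|\le C_n\,\omega_t^n. \]
Gurvits's inequality for mixed discriminants \cite{Gur08} states that $\inf_t\omega_t^n/(t_1\cdots t_n)\le n^n\omega_1\wedge\dots\wedge\omega_n$. Therefore $|\beta_1\wedge\dots\wedge\beta_n|\le C_n'\,\omega_1\wedge\dots\wedge\omega_n$.

Apply this to the pullbacks by $g_a$ of a K\"ahler form $\omega\in h$ and of fixed representatives of the $\alpha_a$. In the remaining $\nu$ places, take $\beta_a=\theta$ and $\omega_a=\theta+\eps\omega$, where $\theta\in x$ is semi-positive. Integrating and letting $\eps\to0$ proves \eqref{eq-dominate}.

Fix $i$, and write $\Theta_i\circ g=\delta(g)\Theta_i$. Let $e_1,\dots,e_j$ be the list in which $\ell(\Theta_0)$ appears $k_0$ times, then $\ell(\Theta_1)$ appears $k_1$ times, and so on up to $\ell(\Theta_{i-1})$. Let $\mathcal Q$ be the span of the $(d-j)$-linear forms on $H$ given by
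\[ q=x^\nu\,\big(p_{e_1}(\bu_1)\alpha_1\big)\cdots\big(p_{e_j}(\bu_j)\alpha_j\big), \]
for all tuples $\bu_a$ in $N$ and all $\alpha_a\in H$. The space $\mathcal Q$ is rational, and it is $G$-invariant because $N$ is normal. By Lemma~\ref{lem-unip}(1), some element of $\mathcal Q$ restricts to $\Theta_i$ on $V$. So $\mathcal Q\ne0$.

In \eqref{eq-dominate}, take $g_a=\bu_a(m_a)$ for $a\le j$, and $g_a=g\in G$ for $a>j$. The two intersection numbers are polynomials in the $m_a$. The one on the right has degree at most $e_1$ in $m_1$. Hence so does the one on the left, and the inequality passes to the coefficients of $m_1^{e_1}$. By Proposition~\ref{prop-flag}(1) and (2), we can repeat this for $m_2,\dots,m_j$ in this order, and the right side ends as a multiple of $\Theta_i(gh)^{d-j}$. Thus
\[ |q(g\alpha_{j+1},\dots,g\alpha_d)|\le C'\delta(g), \]
with $C'$ independent of $g$.

Applying this to the powers of $g$, we see that $q\mapsto q\circ g$ has spectral radius at most $\delta(g)$ on $\mathcal Q$. This map is an automorphism of a lattice in $\mathcal Q$, so $\delta(g)\ge1$. The same holds for $g^{-1}$, whence $\delta(g)=1$.
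\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
Put $\nu=\max\{0,\kappa\}$. If $\nu>0$, some pluricanonical map has image of dimension $\nu$, and $G$ acts on its target by projective linear maps. Choose a $G$-equivariant model $X'\to X$ on which this map is a morphism. In the projective case, take the closure of the graph over the normalization of $X$. In the K\"ahler case, take a canonical principalization of the base ideal \cite{BM97}; it is again K\"ahler.

The group $N$ has null entropy on $X'$, by the birational invariance of dynamical degrees (see \cite[\S2.4]{Hu20} and \cite{DS05}). The space $V$ embeds equivariantly in the corresponding space of $X'$. So passing to $X'$ does not decrease $\rk(G)$, $c(N)$ or $\ell(N)$, and we may assume that $X=X'$. The pullback $x$ of the hyperplane class is then an integral, $G$-invariant nef class with $x^\nu\ne0$. It is semi-positive in the K\"ahler case. If $\nu=0$, put $x=0$.

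Replace $G$ by a neat subgroup of finite index, and $N$ by its intersection with that subgroup. The first inequality of the theorem is Lemma~\ref{lem-unip}(3).

If $\nu=n$, then $\ell(N)=0$ by Lemma~\ref{lem-growth}. Proposition~\ref{prop-rank}, applied to $x^0,\dots,x^{n-1}$, gives $\rk(G)=0$.

Let $\nu<n$, and apply Proposition~\ref{prop-flag} to $\Theta_0=x^\nu$. The $\nu+s+1$ forms
\[ x^0,\ \dots,\ x^{\nu-1},\ \Theta_0,\ \dots,\ \Theta_s \]
are $G$-invariant, by Proposition~\ref{prop-flag}(3) or Lemma~\ref{lem-kahler}. So Proposition~\ref{prop-rank} gives
\[ \rk(G)\le n-\nu-s-1. \]
If $\nu=0$, then $\ell(N)=2s$. If $\nu>0$, then $\ell(N)\le2s+2$ by Lemma~\ref{lem-growth}. In both cases $\rk(G)+\frac12\ell(N)\le n-\max\{1,\nu\}$.
\end{proof}

\begin{example}\label{eg-kappa}
Let $1\le\kappa<n$ and $c\ge1$, and write $n-\kappa=k_1+\dots+k_c$ with $k_i\ge1$. Let $\Gamma$ be the group of Example~\ref{eg-sharp} with block sizes $k_1,\dots,k_c,1$. It acts on $E^{n-\kappa}\times E$ over the last factor.

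Choose a smooth curve $C$ of genus at least $2$ with a non-constant map to $E$. Pulling back along $C^\kappa\to C\to E$ gives an action of $\Gamma$ on $X=E^{n-\kappa}\times C^\kappa$, which has Kodaira dimension $\kappa$. The space $\NS_\bR(E^{n-\kappa+1})$ embeds equivariantly in $\NS_\bR(X)$. So the block unitriangular subgroup $N$ has $c(N)=c$, and $\rk(\Gamma)\ge n-\kappa-c$. The group $N$ has null entropy on $X$. Indeed, it is generated by automorphisms that add a map from one factor to another factor $E$, these are unipotent on $\NS_\bR(X)$, and the unipotent elements of a virtually connected nilpotent linear group form a subgroup. Hence equality holds in Theorem~\ref{thm-general}.
\end{example}

\end{document}
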